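\documentclass{amsart}
\usepackage[hmargin=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\newcommand\one{\mathbf 1}
\newcommand\DD{\mathcal D}
\newcommand\GG{\mathcal G}
\newcommand\BB{\mathcal B}
\newcommand\CC{\mathcal C}
\newcommand\II{\mathcal I}
\newcommand\bY{\mathbf Y}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\AP}{AP}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\title[Convex lattice polygons in a domain]{Second order asymptotics for\\ convex lattice polygons in a domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the number $N(nK)$ of convex lattice polygons contained in a large dilate of a planar convex body $K$. B\'ar\'any found the leading term of its logarithm, which has order $n^{2/3}$. We determine $\log N(nK)$ up to $o(n^{2/15})$, for every $K$ and unconditionally. It equals a maximal entropy, which carries the contribution of the zeros of the zeta function, minus a multiple of $n^{2/15}$ given by the affine curvature of the limit shape and by the decay rate of a kinetic Fokker-Planck semigroup with an absorbing wall. We deduce that a uniform convex lattice polygon in a disk of radius $n$ has perimeter $2\pi n-(c+o(1))n^{7/15}$.
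\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Convex lattice polygons in a domain}

This paper deals with the number $N(nK)$ of convex lattice polygons contained in $nK$, where $K\subset\R^2$ is a compact convex set with nonempty interior and the real parameter $n$ tends to infinity. A convex lattice polygon is the convex hull of a nonempty finite subset of $\Z^2$. The $O(n^4)$ points and segments counted in this way do not affect the results.

The problem goes back to Vershik. For the square, it was solved to leading order by B\'ar\'any \cite{B95}, Vershik \cite{V} and Sinai \cite{Si}. For a general $K$, B\'ar\'any \cite{B97} proved that there is a unique convex body $K_0\subset K$ of maximal affine perimeter $\AP(K_0)$, that most polygons are within distance $o(n)$ of $nK_0$, and that
\begin{equation}\label{eq:Barany}
\log N(nK)=3\Bigl(\frac\kappa4\Bigr)^{1/3}\AP(K_0)\,n^{2/3}+o(n^{2/3}),\qquad \kappa:=\frac{\zeta(3)}{\zeta(2)}.
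\end{equation}
See also the large deviation principle of Vershik and Zeitouni \cite{VZ} and the survey \cite{B02}.

Much more is known for convex lattice chains with prescribed endpoints. There is a local limit theorem \cite{BZ}, and there are asymptotic formulas involving the zeros of $\zeta$, due to Bodini, Duchon, Jacquot and Mutafchiev \cite{BDJM} (for the related digitally convex paths) and to Bureaux and Enriquez \cite{BE}. For polygons in a square, Buffi\`ere and Marchal \cite{BM} obtained Gaussian fluctuations of size $n^{2/3}$. In all these cases the limit shape meets the boundary at finitely many points. When it runs along the boundary, as it does in a disk, the polygon is subject to a continuum of active constraints. To our knowledge, no improvement of the remainder in \eqref{eq:Barany} was known in that situation.

\medskip
We obtain the following results.

\smallskip
(1) For every convex body $K$, we compute $\log N(nK)$ up to $o(n^{2/15})$, and we identify a term of order $n^{2/15}$ created by the boundary.

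\smallskip
(2) We reduce the remainder in \eqref{eq:Barany} to $o(n^{1/3})$, and to $O(n^{1/6+\eps})$ under the Riemann hypothesis.

\smallskip
(3) For a class of bodies which includes the ellipses, we show that the mean distance from a typical polygon to the boundary has order $n^{7/15}$, and we find the constant.

\subsection{Affine curvature, lattice entropy and the Kolmogorov constant}

Let $\T:=\R/2\pi\Z$ and $e_\theta:=(\cos\theta,\sin\theta)$. A vector $v\neq0$ has argument $\theta_v\in(0,2\pi]$, and $v^\perp$ is its rotation by $\pi/2$. A function $g$ on $\T$ is extended to $\R^2$ by $g(v):=|v|g(\theta_v)$. The letter $p$ always ranges over the primitive vectors of $\Z^2$.

We recall some facts from \cite{Sch}. A compact convex set $Q$ has a support function $h_Q(\theta):=\max_{x\in Q}x\cdot e_\theta$ and a length measure
$$
S_Q:=\DD h_Q,\qquad \DD h:=h''+h .
$$
This measure is nonnegative and centered, meaning that $\int e_\theta\,dS_Q=0$. Every finite nonnegative centered measure is the length measure of a compact convex set, which is unique up to translation. We have $\int h_Q\,dS_{Q'}=\int h_{Q'}\,dS_Q$. The perimeter of $Q$ is $\int h_Q\,d\theta$, and $\AP(Q)=\int r^{2/3}d\theta$, where $r$ is the density of the absolutely continuous part of $S_Q$.

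The limit shape satisfies $S_{K_0}=g_0^{-3}d\theta$, where $g_0$ is itself a positive support function. This goes back to \cite{BP} and is proved again in Proposition~\ref{prop:dual}. We may therefore write the Lebesgue decomposition
$$
\mu:=\DD g_0=m\,d\theta+\mu_{\rm sing}\ge0 .
$$
The affine arc length of $\partial K_0$ is $ds=g_0^{-2}d\theta$, and its affine curvature is $k=g_0^3m$ almost everywhere. We set
\begin{equation}\label{eq:I}
\II(K):=\int_{\partial K_0}k^{2/5}\,ds=\int_\T\bigl(g_0^{-2}m\bigr)^{2/5}d\theta .
\end{equation}
This quantity is $0$ for a polygon and $2\pi$ for the unit disk. We call $K$ \emph{regular} if $\mu_{\rm sing}=0$ and $m$ is bounded. Every $C^4$ body with positive curvature and nonnegative affine curvature is regular, and then $K_0=K$.

The face of $Q$ with outer normal $p$ has lattice length $\ell_p(Q):=S_Q(\{\theta_p\})/|p|$. Let $H(x):=(1+x)\log(1+x)-x\log x$ be the entropy of the geometric law with mean $x$. Following the maximum entropy principle of Barvinok and Hartigan \cite{BH}, we define the \emph{lattice entropy}
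\begin{equation}\label{eq:Phi}
\Phi(K):=\sup\Bigl\{\sum_pH(\ell_p(Q));\ Q\subset K\text{ compact and convex}\Bigr\}.
\end{equation}

Finally, let $B$ be a standard Brownian motion and let $X^z_t:=z_1+z_2t+\int_0^tB_s\,ds$ for $z\in\R^2$. We set
\begin{equation}\label{eq:lambda}
Z(t):=\sup_{z}\E\Bigl[e^{-\int_0^tX^z_sds};\ X^z\ge0\text{ on }[0,t]\Bigr],\qquad
\lambda:=-\lim_{t\to\infty}\frac{\log Z(t)}t .
\end{equation}
Thus $\lambda$ is the decay rate associated with the Kolmogorov operator $\frac12\partial_{z_2}^2+z_2\partial_{z_1}-z_1$ on $\{z_1>0\}$, with absorption at the wall. We check in Section~\ref{sec:kolmo} that $\lambda\in(0,\infty)$.

Throughout the paper we use the two scales
\begin{equation}\label{eq:scales}
R:=\Bigl(\frac n{2\kappa}\Bigr)^{1/3},\qquad T:=(6\kappa R^2)^{1/5}=(54\kappa n^2)^{1/15}.
\end{equation}
With this notation, the main term in \eqref{eq:Barany} is $3\kappa R^2\AP(K_0)$.

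\subsection{The main results}

Our first result holds without any regularity assumption.

\begin{theo}[Second order asymptotics]\label{theo:main}
For every convex body $K\subset\R^2$,
$$
\log N(nK)=\Phi(nK)-\lambda\,\II(K)\,(54\kappa)^{1/15}\,n^{2/15}+o(n^{2/15}).
$$
\end{theo}

The mechanism behind the second term was discovered by Hilhorst, Calka and Schehr \cite{HCS} for a different question, namely the probability that $n$ uniform points of a disk are in convex position. By a non-rigorous expansion, they related that probability to integrated Brownian motion near a wall. Using the eigenvalue problem of \cite{GMOR}, which is the one attached to \eqref{eq:lambda}, they predicted a term of order $n^{1/5}$ in its logarithm.

The lattice brings a difficulty which is absent for random points. The edge directions are irregularly distributed, and this perturbs the wall on the very scale at which the repulsion takes place. The prime number theorem, with its classical error term, turns out to be enough to make the perturbation negligible in most directions. A blow-up argument for a fourth order obstacle problem then shows that the exceptional directions do not influence the others.

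\medskip
We next describe the entropy term. Let $\Theta\in[\frac12,1]$ be the supremum of the real parts of the zeros of $\zeta$.

\begin{theo}[Explicit expansions]\label{theo:explicit}
(1) There is $c>0$ such that, for every convex body $K$ and every $\eps>0$,
$$
\log N(nK)=3\kappa R^2\AP(K_0)+O\Bigl(\min\bigl\{n^{1/3}e^{-c\sqrt{\log n}},\,n^{\Theta/3+\eps}\bigr\}\Bigr).
$$

(2) If $K$ is regular, then
$$
\log N(nK)=2\kappa R^2\AP(K_0)-\sum_p\log\bigl(1-e^{-g_0(p)/R}\bigr)-\lambda\II(K)T+o(T).
$$

(3) If $K$ is the unit disk and $\chi_4$ is the nontrivial character modulo $4$, then
$$
\log N(nK)=6\pi\kappa R^2+\frac1{2\pi i}\int_{\Re s=\frac32}\frac{4\Gamma(s)\zeta(s+1)\zeta(\frac s2)L(\frac s2,\chi_4)}{\zeta(s)}R^s\,ds-2\pi\lambda T+o(T).
$$
\end{theo}

The integral in (3) is the counterpart of the sum over the zeros of $\zeta$ in \cite{BDJM,BE}. Under the Riemann hypothesis the remainder in (1) is $O(n^{1/6+\eps})$. For chains, this bound is equivalent to the hypothesis \cite[Theorem~2]{BE}. The bound $\Theta\le11/12$ announced in \cite{OA} would give $O(n^{11/36+\eps})$, but we do not use it.

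\medskip
Our last result locates a typical polygon.

\begin{theo}[Distance to the boundary]\label{theo:gap}
Let $K$ be regular and let $P_n$ be uniform among the convex lattice polygons in $nK$. For every $\varphi\in C(\T)$,
$$
\frac1{RT}\int_\T\varphi\,(nh_K-h_{P_n})\,d\mu\longrightarrow\frac{2\lambda}5\int_{\partial K_0}\varphi\,k^{2/5}ds\quad\text{in probability}.
$$
In particular, for the unit disk,
$$
\frac{2\pi n-\operatorname{perimeter}(P_n)}{n^{7/15}}\longrightarrow\frac{4\pi\lambda}5\Bigl(\frac{27}{16\kappa^4}\Bigr)^{1/15}\quad\text{in probability}.
$$
\end{theo}

The exponent $7/15$ should be compared with the exponent $2/3$ found for the square in \cite{BM}.

\subsection{Organization of the paper}
Section~\ref{sec:arith} contains the arithmetic estimates. In Section~\ref{sec:obstacle} we solve the variational problem \eqref{eq:Phi} and study its Lagrange multiplier on the scale $1/T$. Section~\ref{sec:kolmo} concerns the Kolmogorov semigroup. In Section~\ref{sec:model} we set up the probabilistic model, and in Section~\ref{sec:proofs} we prove the three theorems.

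\section{Arithmetic estimates}\label{sec:arith}

Let $\GG$ be the cone of nonnegative support functions, and let $\GG_A:=\{g\in\GG;\ 1/A\le g\le A\}$. A function $g\in\GG$ is Lipschitz with constant $\max g$. In this section $A$ is fixed, and all estimates are uniform in $g\in\GG_A$.

Define $\alpha$ by $1/q=\sum_{d|q}\alpha(d)$. Then $|\alpha|\le1$ and $\sum\alpha(d)d^{-s}=\zeta(s+1)/\zeta(s)$, so that $\sum\alpha(d)d^{-2}=\kappa$. Moreover $\mathcal A(x):=\sum_{d\le x}\alpha(d)=\sum_{l\le x}M(x/l)/l$, where $M$ is the Mertens function. The classical bounds $M(x)\lesssim xe^{-c\sqrt{\log x}}$ and $M(x)\lesssim_\eps x^{\Theta+\eps}$, see \cite{MV,Ti}, give for $x\ge1$, with a smaller $c$,
\begin{equation}\label{eq:PNT}
|\mathcal A(x)|\lesssim xe^{-c\sqrt{\log x}},\qquad|\mathcal A(x)|\lesssim_\eps x^{\Theta+\eps}.
\end{equation}

\subsection{The partition function}
For $g\in\GG$ we set
$$
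F(g):=-\sum_p\log\bigl(1-e^{-g(p)}\bigr)=\sum_{v\in\Z^2\setminus\{0\}}\frac{e^{-g(v)}}{\gcd v}\in(0,\infty].
$$

\begin{lem}\label{lem:F}
For $g\in\GG_A$ and $\eps>0$,
$$
F(g/R)=\kappa R^2\int_\T g^{-2}d\theta+O\bigl(\min\{Re^{-c\sqrt{\log R}},R^{\Theta+\eps}\}\bigr).
$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:F}]
Let $G(s):=\sum_{v\ne0}e^{-sg(v)}-s^{-2}\int_\T g^{-2}$ and $f:=ge^{-g}$ on $\R^2$. Then
$$
-sG'(s)=\sum_{v\in\Z^2}f(sv)-s^{-2}\int_{\R^2}f,
$$
which is $O(s^{-2})$ for $s\ge1$. We claim that it is also bounded for $s\le1$. On a square, the difference between the value of a smooth function at the center and its mean is at most a constant times the $L^1$ norm of its Hessian. Indeed, $W^{2,1}$ embeds in $C^0$ and the difference vanishes on affine functions. The constant does not depend on the size of the square. Since $g$ is convex and homogeneous, $D^2f$ is a measure of bounded total variation. We mollify $f$ and sum over the squares of side $s$ centered at the points $sv$, which proves the claim.

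By partial summation,
$$
\Bigl|F(g/R)-\kappa R^2\int_\T g^{-2}\Bigr|=\Bigl|\sum_d\alpha(d)G(d/R)\Bigr|\lesssim\int_1^\infty|\mathcal A(x)|\min\Bigl(1,\frac{R^2}{x^2}\Bigr)\frac{dx}x ,
$$
and we conclude with \eqref{eq:PNT}.
\end{proof}

\subsection{Equidistribution of the directions}
For $j=1,2,3$ we define the measures on $\T$
$$
\nu_j[g]:=\sum_{v\ne0}\frac{|v|^je^{-g(v)/R}}{\gcd v}\,\delta_{\theta_v},\qquad
E_j[g]:=\nu_j[g]-(j+1)!\,\kappa R^{j+2}g^{-j-2}\,d\theta .
$$
In particular $\nu_1[g]=ng^{-3}d\theta+E_1[g]$. We use the norm
$$
\|\psi\|_T^2:=T\|\psi\|_{L^2}^2+T^{-1}\|\psi'\|_{L^2}^2,
$$
which is the $H^1$ norm in the variable $T\theta$.

\begin{lem}\label{lem:Farey}
There is $\eps_n\to0$ such that, for $g\in\GG_A$, $j\in\{1,2,3\}$ and $\psi\in H^1(\T)$,
\begin{equation}\label{eq:Farey}
\Bigl|\int\psi\,dE_j[g]\Bigr|\le\eps_nR^{j+1}\|\psi\|_T .
\end{equation}
Consequently there are functions $a_n,b_n$, depending on $g$, such that
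\begin{equation}\label{eq:ab}
n^{-1}E_1[g]=T^{-2}a_n+T^{-3}b_n',\qquad\|a_n\|_{L^2(\T)}+\|b_n\|_{L^2(\T)}\lesssim\eps_n .
\end{equation}
\end{lem}

The proof uses the Fourier expansion of the Farey sequence, in the tradition of Franel \cite{Fr}.

\begin{proof}[Proof of Lemma~\ref{lem:Farey}]
Parametrize the boundary of $[-1,1]^2$ by arc length as $\gamma(\tau)$, $\tau\in\R/8\Z$, with $\gamma(0)=(1,0)$. The change of variable between $\tau$ and $\theta$ is bi-Lipschitz, so we may compute $\|\cdot\|_T$ in the variable $\tau$. Every $v\in\Z^2\setminus\{0\}$ is uniquely written as $q\gamma(a/q)$ with $q\ge1$ and $a\in\Z/8q\Z$, and then $\gcd v=\gcd(a,q)$.

\smallskip\noindent\emph{Step 1.}
For $r>0$, consider the measure
$$
\rho_r:=\sum_{q\le r}\ \sum_{a\bmod 8q}\frac{\delta_{a/q}}{\gcd(a,q)}-\frac\kappa2r^2\,d\tau .
$$
It is $1$-periodic. Expanding $1/\gcd$ by means of $\alpha$, we find its Fourier coefficients on one period:
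$$
\hat\rho_r(l)=\sum_{q|l}q\,\mathcal A(r/q)\quad(l\ne0),\qquad
\hat\rho_r(0)=\sum_{d\le r}\alpha(d)\sum_{q\le r/d}q-\frac\kappa2r^2=O(r\log(2+r)).
$$
Let $\mathrm d(l)$ be the number of positive divisors of $l$. By \eqref{eq:PNT}, $|\hat\rho_r(l)|\lesssim r\,\mathrm d(l)$ for $l\ne0$. When $r\ge R^{3/4}$ and $0<|l|\le R^{1/2}$, this bound improves by a factor $e^{-c\sqrt{\log R}/2}$. Since $\sum_{l\le x}\mathrm d(l)^2\lesssim x\log^3(2x)$ and $T\asymp R^{2/5}$,
$$
\sum_{l\ne0}\frac{\mathrm d(l)^2}{T+l^2/T}\lesssim\log^3R,\qquad
\sum_{|l|>R^{1/2}}\frac{\mathrm d(l)^2}{T+l^2/T}\lesssim R^{-1/10}\log^3R .
$$
Treating $r<R^{3/4}$ and $r\ge R^{3/4}$ separately, we obtain, uniformly in $r>0$,
\begin{equation}\label{eq:rho}
\Bigl|\int\psi\,d\rho_r\Bigr|\lesssim\|\psi\|_T\Bigl(\sum_{l}\frac{|\hat\rho_r(l)|^2}{T+l^2/T}\Bigr)^{1/2}\le o(R)\,(1+r/R)^2\,\|\psi\|_T .
\end{equation}

\smallskip\noindent\emph{Step 2.}
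Let $f(r,\tau):=|r\gamma(\tau)|^je^{-rg(\gamma(\tau))/R}$. The Lebesgue measure of $\R^2$ is $r\,dr\,d\tau$, so partial summation gives
$$
\int\psi\,dE_j[g]=-\int_0^\infty\Bigl(\int\psi\,\partial_rf(r,\cdot)\,d\rho_r\Bigr)dr .
$$
We have $\|\partial_rf(r,\cdot)\|_{W^{1,\infty}}\lesssim R^{j-1}e^{-cr/R}$, and multiplication by a Lipschitz function is bounded for $\|\cdot\|_T$, uniformly in $T\ge1$. Hence \eqref{eq:rho} implies \eqref{eq:Farey}. Since $R^2/n\asymp T^{-5/2}$, the case $j=1$ reads
$$
n^{-1}\Bigl|\int\psi\,dE_1[g]\Bigr|\lesssim\eps_n\bigl(T^{-2}\|\psi\|_{L^2}+T^{-3}\|\psi'\|_{L^2}\bigr),
$$
and \eqref{eq:ab} follows from the Hahn-Banach theorem.
\end{proof}

\section{The obstacle problem}\label{sec:obstacle}

\subsection{Duality}
On $\GG$ we consider the convex functionals
$$
J(g):=\int g^{-2}d\theta+2\int g\,dS_K,\qquad\Psi_n(g):=F(g/R)+\frac nR\int g\,dS_K .
$$
Since $n/R=2\kappa R^2$, the difference $\Psi_n-\kappa R^2J$ is the remainder in Lemma~\ref{lem:F}.

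\begin{prop}\label{prop:dual}
(1) $J$ has a unique minimizer $g_0$, which is positive. With $\mu:=\DD g_0$,
$$
S_{K_0}=g_0^{-3}d\theta,\qquad h_{K_0}=h_K\ \text{on }\supp\mu,\qquad\int g_0\,dS_K=\int g_0^{-2}d\theta=\AP(K_0).
$$

(2) $\Psi_n$ has a minimizer $g_n$, and $g_n\to g_0$ uniformly. Set $\mu_n:=\DD g_n$. For large $n$ there is a compact convex set $Q_n\subset nK$ such that
$$
S_{Q_n}=\nu_1[g_n],\qquad h_{Q_n}=nh_K\ \text{on }\supp\mu_n,
$$
and $\Phi(nK)=\Psi_n(g_n)$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
\emph{Step 1. Existence and convergence.}
If $K$ contains a disk of radius $r$, then $\int g\,dS_K\ge r\int g\,d\theta\ge2r\max g$ for $g\in\GG$. By Ascoli's theorem and Fatou's lemma, the sublevel sets of $J$ and $\Psi_n$ are compact in $C(\T)$, so minimizers exist. The minimizer of $J$ is unique by strict convexity. It is positive, because $\int g^{-2}=\infty$ when the Lipschitz function $g$ has a zero.

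We have $\Psi_n(g_n)\le\Psi_n(g_0)=\kappa R^2(J(g_0)+o(1))$, so $(g_n)$ is relatively compact. Let $g$ be a limit point and let $\eta>0$. From $F(g_n/R)\ge F((g_n+\eta)/R)$ and Lemma~\ref{lem:F} we get $\int(g+\eta)^{-2}+2\int g\,dS_K\le J(g_0)$. Letting $\eta\to0$ gives $g=g_0$.

\smallskip\noindent\emph{Step 2. Optimality conditions.}
Let $(g,\nu,K')$ be either $(g_0,g_0^{-3}d\theta,K)$ or $(g_n,\nu_1[g_n],nK)$, with $n$ so large that $g_n>0$. Differentiating at the minimizer, we find
$$
\int\psi\,d\nu\le\int\psi\,dS_{K'}\quad\text{for every support function }\psi,
$$
with equality for $\psi=g$. The choices $\psi=\pm x\cdot e_\theta$ show that $\nu$ is centered, so $\nu=S_Q$ for some $Q$. Translate $Q$ so as to maximize $\beta:=\min(h_{K'}-h_Q)$. The directions where this minimum is attained do not lie in an open half-circle, for otherwise a small translation would increase $\beta$. They therefore carry a centered probability measure, which we write as $\DD\psi$. Then $\beta=\int\psi\,d(S_{K'}-\nu)\ge0$, that is $Q\subset K'$. The equality for $\psi=g$ gives $h_Q=h_{K'}$ on $\supp\DD g$.

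\smallskip\noindent\emph{Step 3. Identification.}
In the first case, $\int g_0\,dS_K=\int g_0^{-2}=\AP(Q)$. The inequality $3r^{2/3}\le g_0^{-2}+2g_0r$ shows that $3\AP(Q')\le J(g_0)=3\AP(Q)$ for every convex $Q'\subset K$. Hence $Q=K_0$.

In the second case we set $Q_n:=Q$. For $s>0$ we have $H(x)\le sx-\log(1-e^{-s})$, with equality at $x=1/(e^s-1)$. Taking $s=g_n(p)/R$, we get, for every convex $Q'\subset nK$,
$$
\sum_pH(\ell_p(Q'))\le F(g_n/R)+\frac1R\int g_n\,dS_{Q'}\le\Psi_n(g_n).
$$
Both inequalities are equalities for $Q'=Q_n$, since $\ell_p(Q_n)=1/(e^{g_n(p)/R}-1)$.
\end{proof}

From now on $A$ is fixed so that $g_0,g_n\in\GG_A$ for large $n$. We set
$$
u_n:=g_n-g_0,\qquad w_n:=h_{K_0}-n^{-1}h_{Q_n}.
$$
Write $g_0^{-3}-g_n^{-3}=c_nu_n$, where $c_n\to3g_0^{-4}$ uniformly. Proposition~\ref{prop:dual} and \eqref{eq:ab}, applied to $g_n$, give
\begin{equation}\label{eq:system}
\DD u_n=\mu_n-\mu,\qquad\DD w_n=c_nu_n-T^{-2}a_n-T^{-3}b_n',
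\end{equation}
together with the sign conditions
\begin{equation}\label{eq:signs}
w_n\ge0\ \text{ on }\supp\mu,\qquad w_n\le0\ \text{ on }\supp\mu_n .
\end{equation}

\subsection{Local convergence of the multiplier}
The measures $\mu_n$ converge weakly to $\mu$. We need this convergence on the much finer scale $1/T$.

\begin{prop}\label{prop:local}
Every sequence $n\to\infty$ has a subsequence along which, for almost every $\theta\in\T$, the measures $E\mapsto T\mu_n(\theta+E/T)$ converge vaguely on $\R$ to $m(\theta)\,dt$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Functions and measures on $\T$ are regarded as periodic on $\R$.

\smallskip\noindent\emph{Step 1. The set $\{m=0\}$.}
Up to a Lebesgue null set, it is a countable union of compact sets $E$ with $\mu(E)=0$. For such an $E$ and $r>0$, weak convergence gives
$$
\int_ET\mu_n\bigl([\theta-r/T,\theta+r/T]\bigr)d\theta\le2r\,\mu_n\bigl(\{\operatorname{dist}(\cdot,E)\le r/T\}\bigr)\to0 .
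$$
A diagonal extraction proves the statement on $\{m=0\}$.

\smallskip\noindent\emph{Step 2. Blow-up.}
By the Hardy-Littlewood inequality and a further extraction, the maximal function of $|a_n|+|b_n|$ tends to $0$ almost everywhere. Fix a point $\theta_0$ where this holds, where $m_0:=m(\theta_0)>0$, and where $\ell^{-1}\mu(\theta_0+\ell\,\cdot)\to m_0\,dt$ vaguely as $\ell\to0$. Almost every point of $\{m>0\}$ is of this kind. We claim that
\begin{equation}\label{eq:claim}
\sup_{\ell\ge1/T}\omega_n(\ell)\to0,\qquad\omega_n(\ell):=\ell^{-2}\max_{|\theta-\theta_0|\le\ell}|u_n(\theta)| .
\end{equation}
The claim implies $T^2u_n(\theta_0+\cdot/T)\to0$ locally uniformly, and the first equation in \eqref{eq:system} then gives the result.

Suppose that, along a subsequence, the supremum exceeds some $\eta\in(0,m_0/2)$. Let $\ell_n\ge1/T$ be the largest $\ell$ with $\omega_n(\ell)\ge\eta$. Then $\ell_n^2\le\|u_n\|_\infty/\eta\to0$. Define
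$$
U_n(t):=\ell_n^{-2}u_n(\theta_0+\ell_nt),\qquad W_n(t):=\ell_n^{-4}w_n(\theta_0+\ell_nt),
$$
so that $|U_n(t)|\le\eta\max(1,t^2)$ and $\max_{[-1,1]}|U_n|=\eta$. We have
$$
U_n''+\ell_n^2U_n=\ell_n^{-1}\mu_n(\theta_0+\ell_n\cdot)-\ell_n^{-1}\mu(\theta_0+\ell_n\cdot).
$$
Testing against smooth cutoffs, we see that the first measure on the right is locally bounded. Hence the $U_n$ are locally equi-Lipschitz. After extraction, $U_n\to U$ locally uniformly, and that measure converges vaguely to $\mu_\infty:=U''+m_0\,dt\ge0$. The support of $\mu_\infty$ is unbounded in both directions. Otherwise we would have $U(t)\sim-m_0t^2/2$ at one end, which is excluded by $\eta<m_0/2$.

\smallskip\noindent\emph{Step 3. Convergence of $W_n$.}
Denote composition with $t\mapsto\theta_0+\ell_nt$ by a tilde. The second equation in \eqref{eq:system} becomes
$$
W_n''+\ell_n^2W_n=\tilde c_nU_n-(T\ell_n)^{-2}\tilde a_n-(T\ell_n)^{-3}(\tilde b_n)' .
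$$
Here $T\ell_n\ge1$, and $\tilde a_n,\tilde b_n\to0$ in $L^1_{\rm loc}$ by the choice of $\theta_0$. By Duhamel's formula, $W_n$ is the sum of a locally uniformly convergent sequence and of a linear combination of $\cos(\ell_nt)$ and $\ell_n^{-1}\sin(\ell_nt)$.

By \eqref{eq:signs}, every real number is a limit of points where $W_n\ge0$, and every point of $\supp\mu_\infty$ is a limit of points where $W_n\le0$. Thus every point of $\supp\mu_\infty$ is a limit of zeros of $W_n$. Using two such points, we see that the coefficients of the linear combination are bounded. After extraction, $W_n$ converges locally uniformly to a function $W\in C^2(\R)$ such that
$$
W''=c\,U,\qquad W\ge0,\qquad W=0\ \text{ on }\supp\mu_\infty,
$$
where $c:=3g_0(\theta_0)^{-4}$.

\smallskip\noindent\emph{Step 4. A Liouville property.}
Let $(t_1,t_2)$ be a component of $\R\setminus\supp\mu_\infty$. It is bounded by Step~2. We have $W''''=-cm_0$ on it, and $W=W'=0$ at both ends. Therefore
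$$
W(t)=-\frac{cm_0}{24}(t-t_1)^2(t-t_2)^2<0\quad\text{on }(t_1,t_2),
$$
which is impossible. So $\supp\mu_\infty=\R$, whence $W=0$ and $U=0$. This contradicts $\max_{[-1,1]}|U|=\eta$ and proves \eqref{eq:claim}.
\end{proof}

\subsection{The regular case}

\begin{prop}\label{prop:regular}
If $K$ is regular, then $\Psi_n(g_0)=\Phi(nK)+o(T)$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
All norms are in $L^2(\T)$. By \eqref{eq:system} and regularity, $u_n''\ge-C$. Hence $u_n(\theta+h)\ge u_n(\theta)+hu_n'(\theta)-Ch^2/2$ for almost every $\theta$. Taking $h=\pm1/T$, we get $\|u_n'\|\lesssim T\|u_n\|+1/T$. With \eqref{eq:ab}, this gives for $g\in\{g_0,g_n\}$
\begin{equation}\label{eq:uE}
n^{-1}\Bigl|\int u_n\,dE_1[g]\Bigr|\lesssim\eps_n\bigl(T^{-2}\|u_n\|+T^{-4}\bigr).
\end{equation}
By \eqref{eq:signs} and \eqref{eq:system},
$$
0\ge\int w_n\,d(\mu_n-\mu)=\int u_n\,d\DD w_n=\int c_nu_n^2\,d\theta-n^{-1}\int u_n\,dE_1[g_n],
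$$
so that $\|u_n\|=o(T^{-2})$. Next, $\int u_n\,d(S_K-S_{K_0})=\int(h_K-h_{K_0})\,d\mu_n\ge0$. The convexity of $\Psi_n$ therefore yields
$$
0\le\Psi_n(g_0)-\Psi_n(g_n)\le\frac1R\int u_n\,d\bigl(\nu_1[g_0]-nS_K\bigr)\le\frac1R\int u_n\,dE_1[g_0].
$$
The last term is $o(T)$, by \eqref{eq:uE} and $n/R=T^5/3$.
\end{proof}

\section{The Kolmogorov semigroup with an absorbing wall}\label{sec:kolmo}

For constants $\sigma>0$ and $m\ge0$, we now let $X^z_t:=z_1+z_2t+\sigma\int_0^tB_s\,ds$ and
$$
P_tf(z):=\E\Bigl[e^{-m\int_0^tX^z_sds}f(X^z_t,\dot X^z_t);\ X^z\ge0\text{ on }[0,t]\Bigr].
$$
We define $P^\circ_t$ in the same way, with $X^z>0$ in place of $X^z\ge0$. Both families are semigroups. For $m>0$, Brownian scaling gives
\begin{equation}\label{eq:scaling}
\|P_t\one\|_\infty=Z\bigl((\sigma m)^{2/5}t\bigr).
\end{equation}

We shall show that the decay rate is already achieved by the paths which return to a given small box. We combine a confinement estimate with a Doeblin condition that is required only away from the wall. This is the Harris-type approach to the first eigenvalue of non-conservative kinetic equations. We refer to \cite{CGMM} for bounded position domains, and to \cite{LRR} for a spectral treatment of the absorbed Langevin process. The argument below is self-contained.

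\subsection{Positivity}
The law of $X^z$ charges every open subset of $C^1([0,t])$ which contains a function with initial data $z$. The probability of an open set is lower semicontinuous in $(z,\sigma)$. Fix $\delta>0$ and set
$$
\BB:=(\delta/3,2\delta/3)\times(-1,1).
$$
By compactness, there is $c_\delta>0$, uniform for $\sigma$ in a compact subset of $(0,\infty)$, such that
\begin{equation}\label{eq:tube}
\mathbb P\bigl(0<X^z<\delta\text{ on }[0,1],\ (X^z_1,\dot X^z_1)\in\BB\bigr)\ge c_\delta,\qquad z\in\overline\BB .
\end{equation}

Similarly, for every compact set $\CC\subset(0,\infty)\times\R$ there is $c>0$ such that
\begin{equation}\label{eq:Doeblin}
P_1^\circ f\ge c\,\one_\CC\int_\CC f\,dz,\qquad f\ge0 .
\end{equation}
Indeed, given its final state $z'$, the path is the cubic polynomial with end data $z,z'$ plus a centered Gaussian bridge. The law of this bridge does not depend on $(z,z')$, and its support contains all smooth functions with zero end data. The conditional expectation of $e^{-m\int X}\one_{X>0}$ is therefore positive and lower semicontinuous on $\CC\times\CC$. The same is true of the Gaussian density of the final state, and \eqref{eq:Doeblin} follows.

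The function $Z$ is submultiplicative. Thus the limit \eqref{eq:lambda} exists, it is finite by \eqref{eq:tube}, and $Z(t)\ge e^{-\lambda t}$. It is positive because $Z(1)\le\sup_z\E e^{-|\int_0^1X^z|}<1$, the integral being a Gaussian variable with fixed positive variance.

\subsection{Localization of the decay rate}
For an integer $L\ge1$, let
$$
\underline Z^{\sigma,m}(L):=\inf_{z\in\overline\BB}P_L^\circ\one_\BB(z).
$$

\begin{prop}\label{prop:kolmo}
We have $\underline Z^{\sigma,m}(L)\ge(c_\delta e^{-m\delta})^L$ and
$$
\lim_{L\to\infty}\frac1L\log\underline Z^{\sigma,m}(L)\ge-\lambda(\sigma m)^{2/5}.
$$
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:kolmo}]
The sequence is supermultiplicative, so the limit exists, and the first bound follows from \eqref{eq:tube}. By monotonicity in $m$ we may assume $m>0$. Set $\Lambda:=\lambda(\sigma m)^{2/5}$ and fix $\eps\in(0,1)$.

\smallskip\noindent\emph{Step 1. Confinement.}
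We have $P_1\one(z)\le\E e^{-m\int_0^1|X^z|}\to0$ as $|z|\to\infty$, and $P_1\one(z)=0$ for $z_1<0$. Choose a compact set $\CC_0\subset[0,\infty)\times\R$ outside which $P_1\one\le e^{-\Lambda-1}$, and let $q_j:=\sup_{\CC_0}P_j\one_{\CC_0}$. We decompose a path at the first and last integer times it spends in $\CC_0$. This gives
$$
e^{-\Lambda L}\le\|P_L\one\|_\infty\le e^{-(\Lambda+1)L}+(L+1)\sum_{j=0}^Lq_j\,e^{-(\Lambda+1)(L-j-1)} .
$$
Hence $q_j>e^{-(\Lambda+\eps)j}$ for infinitely many $j$. For these $j$ we pick $z^j\in\CC_0$ with $P_j\one_{\CC_0}(z^j)\ge e^{-(\Lambda+\eps)j}$.

\smallskip\noindent\emph{Step 2. Moving away from the wall.}
Let
$$
\CC':=\CC_0+[\eps,3\eps]\times[0,\eps],\qquad\CC_j:=z^j+[\eps,2\eps]\times[0,\eps/j]\subset\CC'.
$$
For $z\in\CC_j$ we have $\eps\le X^z-X^{z^j}\le3\eps$ on $[0,j]$, and therefore $P_j^\circ\one_{\CC'}(z)\ge e^{-(\Lambda+\eps+3m\eps)j}$. We apply \eqref{eq:Doeblin} on $\CC'\cup\overline\BB$ during the first and the last unit of time, and we get
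$$
\underline Z^{\sigma,m}(j+2)\ge c^2|\BB|\,\frac{\eps^2}j\,e^{-(\Lambda+\eps+3m\eps)j},
$$
with $c$ independent of $j$. We let $j\to\infty$ and then $\eps\to0$.
\end{proof}

\section{The probabilistic model}\label{sec:model}

\subsection{An exact formula}
We use Sinai's product measure \cite{Si}, with a parameter depending on the direction. Let $g\in\{g_0,g_n\}$, and let $(\omega_p)$ be independent variables with
$$
\mathbb P(\omega_p=j)=\bigl(1-e^{-g(p)/R}\bigr)e^{-jg(p)/R},\qquad j\ge0 .
$$
The random measure $S:=\sum_p\omega_p|p|\delta_{\theta_p}$ has finitely many atoms and mean $\nu_1[g]$. The variable $\omega_p|p|$ has variance $\nu_2[g](\{\theta_p\})$, and its third absolute centered moment is at most $C\nu_3[g](\{\theta_p\})$.

For $x\in\Z^2$ and $\theta\in[0,2\pi]$, let
$$
x(\theta):=x+\sum_{\theta_p\le\theta}\omega_p\,p^\perp,\qquad h_x(\theta):=x(\theta)\cdot e_\theta .
$$
The function $h_x$ is continuous, its right derivative is $x(\theta)\cdot e_\theta^\perp$, and $\DD h_x=S$. If $x(2\pi)=x$, then $h_x$ is the support function of a convex lattice polygon. Each polygon arises from exactly one pair $(x,\omega)$. For a polygon $P$,
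$$
\mathbb P(S=S_P)=e^{-F(g/R)-\frac1R\int g\,dS_P}=e^{-\Psi_n(g)+\frac1R\int(nh_K-h_P)\,d\DD g}.
$$
Consequently, for any function $f\ge0$,
\begin{equation}\label{eq:exact}
\sum_{P\subset nK}f(h_P)=e^{\Psi_n(g)}\sum_{x\in\Z^2}\E\Bigl[f(h_x)\,e^{-\frac1R\int(nh_K-h_x)\,d\DD g};\ h_x\le nh_K,\ x(2\pi)=x\Bigr].
\end{equation}
Only the $O(n^2)$ points $x\in nK$ contribute.

\subsection{The gap process}
For $t\in[0,2\pi T]$, set
$$
V(t):=\frac1{RT^2}\,(\nu_1[g]-S)\bigl((0,t/T]\bigr).
$$
This is a centered process with independent increments. When $g=g_n$, we have $S_{Q_n}=\nu_1[g]$, and the rescaled gap
$$
Y(t):=\frac1{RT}(h_{Q_n}-h_x)(t/T)
$$
solves
\begin{equation}\label{eq:Y}
d\dot Y=-T^{-2}Y\,dt+dV .
\end{equation}
We take $\dot Y$ right continuous and write $\bY:=(Y,\dot Y)$, which is a Markov process. Since $h_{Q_n}$ is periodic, the condition $x(2\pi)=x$ is equivalent to $\bY(2\pi T)=\bY(0)$.

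Fix an integer $L\ge1$. We cut $(0,2\pi T]$ into $\lfloor2\pi T/L\rfloor$ \emph{blocks} $I=(t_I,t_I+L_n]$ of equal length $L_n\to L$. The block containing $T\theta$ is denoted by $I(\theta)$. The solution of \eqref{eq:Y} which starts from the state $z$ at time $t_I$ is, at time $t_I+t$,
$$
Y_I^z(t):=z_1\cos\frac tT+z_2T\sin\frac tT+\int_0^t\cos\Bigl(\frac{t-s}T\Bigr)\bigl(V(t_I+s)-V(t_I)\bigr)ds .
$$
Finally, we set $\sigma(\theta):=g_0(\theta)^{-2}$.

\begin{lem}\label{lem:Donsker}
Let $g\in\{g_0,g_n\}$, $t_I/T\to\theta$ and $z^n\to z$. On a suitable probability space, $|Y_I^{z^n}-X^z|+|\dot Y_I^{z^n}-\dot X^z|\to0$ uniformly on $[0,L_n]$, almost surely, where $X^z$ has parameter $\sigma(\theta)$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:Donsker}]
Apply \eqref{eq:Farey} to $\psi=\varphi(T\cdot-t_I)$ with $\varphi\in C_c^1(\R)$, for which $\|\psi\|_T=\|\varphi\|_{H^1}$. Approximating indicator functions from above and below, we find that the variance of $V(t_I+t)-V(t_I)$ is
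$$
\frac{6\kappa R^4}{R^2T^4}\,g_0(\theta)^{-4}\,\frac tT+o(1)=\sigma(\theta)^2t+o(1).
$$
In the same way, the third absolute moments of its independent summands add up to $O(R^2T^{-7})=O(T^{-2})$. The functional central limit theorem \cite[Chapter~7, Theorem~1.4]{EK} shows that $V(t_I+\cdot)-V(t_I)$ converges in law to $\sigma(\theta)B$. We conclude with Skorokhod's representation and the formula for $Y_I^z$.
\end{proof}

\subsection{Closing the polygon}
Let $g=g_n$ and fix $\delta>0$. As $x$ ranges over $\Z^2$, the state $\bY(0)$ ranges over a translate of the lattice $(RT)^{-1}\Z\times(RT^2)^{-1}\Z$. We may thus choose $x=x_n$ so that
$$
z_n^*:=\bY(0)\to(\delta/2,0).
$$
Let $I_*$ be the last block.

\begin{lem}\label{lem:closing}
There is $c=c(K,\delta,L)>0$ such that the following holds for large $n$. Conditionally on any configuration of the earlier blocks with $\bY(t_{I_*})\in\BB$,
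$$
\mathbb P\bigl(0<Y<\delta\text{ on }I_*,\ \bY(2\pi T)=z_n^*\bigr)\ge cR^{-2}T^{-3}.
$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:closing}]
We shift time so that $I_*=(-L_n,0]$, and we pass to fixed coordinates by setting
$$
W(t):=\Bigl(Y\cos\frac tT-\dot Y\,T\sin\frac tT,\ \frac YT\sin\frac tT+\dot Y\cos\frac tT\Bigr).
$$
Then $W(0)=\bY(0)$ in the shifted time, and $Y=W_1\cos\frac tT+W_2T\sin\frac tT$. For $s<t\le0$,
$$
W(t)-W(s)=\Bigl(\frac{\Sigma_2-\E\Sigma_2}{RT},\ -\frac{\Sigma_1-\E\Sigma_1}{RT^2}\Bigr),
$$
where $\Sigma\in\Z^2$ is the sum of the vectors $\omega_pp$ over the sector $2\pi+s/T<\theta_p\le2\pi+t/T$. By Lemma~\ref{lem:Donsker}, this increment converges in law to $\sigma(0)\int_s^t(-r,1)\,dB_r$. Let $\phi_{s,t}$ be the density of that Gaussian vector.

\smallskip\noindent\emph{Step 1. A local limit theorem.}
We show that, for fixed $s<t$,
\begin{equation}\label{eq:LLT}
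R^2T^3\,\mathbb P\bigl(W(t)-W(s)=w\bigr)-\phi_{s,t}(w)\to0,
\end{equation}
uniformly over the values $w$ which correspond to points $\Sigma\in\Z^2$.

The sector contains an axis-parallel rectangle $\Delta$ of lattice points, with sides $q_1\asymp R$ and $q_2\asymp R/T$, on which $|v|\lesssim R$ and $0<|v_2|\lesssim R/T$. By M\"obius inversion, $\Delta$ contains $6\pi^{-2}q_1q_2+O(R\log R)\ge0.6\,|\Delta|$ primitive points. Let $i\in\{1,2\}$, let $1\le j\le q_i/10$, and let $b$ be $j$ times the $i$-th basis vector. Since $|\Delta\cup(\Delta-b)|\le1.1\,|\Delta|$, there are at least $0.1\,|\Delta|$ pairs $p,p+b$ of primitive points in $\Delta$. For $\xi\in[-\pi,\pi]^2$ we can choose $j$ so that $\min(1,q_i|\xi_i|)\lesssim j|\xi_i|\le\pi$. Moreover
$$
1-\cos(\xi\cdot b)\le2\bigl(1-\cos(\xi\cdot p)\bigr)+2\bigl(1-\cos(\xi\cdot(p+b))\bigr).
$$
For $p\in\Delta$, the probabilities of $\omega_p=0$ and $\omega_p=1$ are bounded below, so $|\E e^{i\omega_p\xi\cdot p}|\le e^{-c(1-\cos\xi\cdot p)}$. As $|\Delta|\asymp T^4$, we obtain
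$$
|\E e^{i\xi\cdot\Sigma}|\le\exp\Bigl(-c\min\bigl\{T^4,\ (RT^2\xi_1)^2+(RT\xi_2)^2\bigr\}\Bigr).
$$
Fourier inversion and dominated convergence now give \eqref{eq:LLT}.

\smallskip\noindent\emph{Step 2. The end of the block.}
Let $\eta\in(0,1/2)$. By scaling, $\phi_{-\eta,-\eta/2}$ and $\phi_{-\eta/2,0}$ are at most $C\eta^{-2}$, and $\phi_{-\eta,0}\ge2c\eta^{-2}$ on some open ball $\mathcal U_\eta$ centered at $0$, of radius at most $\delta/8$. Here $c$ and $C$ do not depend on $\eta$.

Condition on a past for which $z_n^*-W(-\eta)\in\mathcal U_\eta$. The event $G:=\{W(0)=z_n^*\}$ prescribes an integer value for the remaining sum $\Sigma$. By \eqref{eq:LLT}, its probability is at least $c\eta^{-2}R^{-2}T^{-3}$ for large $n$.

Suppose that $G$ holds and that $|W-z_n^*|>\delta/4$ somewhere on $[-\eta,0]$. Then the oscillation of $W$ exceeds $\delta/8$ on one half of this interval. By Doob's inequality, such an oscillation has probability at most $C\eta\delta^{-2}$. Given that half, $G$ prescribes the independent increment on the other half. By \eqref{eq:LLT} again, this part of $G$ has probability at most $C\eta\delta^{-2}\cdot\eta^{-2}R^{-2}T^{-3}$. We fix $\eta$ so small that this is less than half of our lower bound for $G$. On the rest of $G$ we have
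$$
|Y-\delta/2|\le(1+\eta)\delta/4+o(1)<\delta/2\quad\text{on }[-\eta,0].
$$

\smallskip\noindent\emph{Step 3. The beginning of the block.}
Starting from any state in $\BB$ at time $-L_n$, the probability that $0<Y<\delta$ on $[-L_n,-\eta]$ and $z_n^*-W(-\eta)\in\mathcal U_\eta$ is bounded below. This follows from Lemma~\ref{lem:Donsker}, the compactness of $\overline\BB$ and the support property of $X^z$. Indeed, every state of $\overline\BB$ can be joined to $(\delta/2,0)$ by a smooth path with values in $(0,\delta)$. Together with Step~2, this proves the lemma.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

In Sections~\ref{sec:upper} and~\ref{sec:lower} we prove Theorem~\ref{theo:main}. We take $g=g_n$ and $f=1$ in \eqref{eq:exact}. It is enough to argue along a subsequence given by Proposition~\ref{prop:local}. For a block $I$, define $\mu_I(E):=T\mu_n((t_I+E)/T)$ for $E\subset(0,L_n]$. Then
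\begin{equation}\label{eq:muI}
\mu_{I(\theta)}\to m(\theta)\one_{[0,L]}\,dt\quad\text{weakly, for almost every }\theta .
\end{equation}
Since $h_{Q_n}=nh_K$ on $\supp\mu_n$, we also have
$$
\frac1R\int(nh_K-h_x)\,d\mu_n=\sum_I\int Y(t_I+t)\,\mu_I(dt).
$$

\subsection{The upper bound}\label{sec:upper}
If $h_x\le nh_K$, then $Y(t_I+\cdot)\ge0$ on $\supp\mu_I$ for every block. We drop the other constraints in \eqref{eq:exact} and use the Markov property. This gives
$$
N(nK)\le Cn^2e^{\Phi(nK)}\prod_I\overline b_I,\qquad
\overline b_I:=\sup_{z\in\R^2}\E\Bigl[e^{-\int Y_I^zd\mu_I};\ Y_I^z\ge0\text{ on }\supp\mu_I\Bigr]\le1 .
$$
Let $\theta$ satisfy \eqref{eq:muI} and $m(\theta)>0$. We claim that
\begin{equation}\label{eq:upperblock}
\limsup_n\overline b_{I(\theta)}\le Z\bigl((\sigma m)(\theta)^{2/5}L\bigr).
\end{equation}
Take nearly optimal states $z^n$ and pass to a subsequence. Suppose first that $|z^n|\to\infty$. We may assume that $Y_I^{z^n}/|z^n|$ converges in probability to a nonzero affine function. The expectation is at most $\E e^{-\int|Y_I^{z^n}|d\mu_I}$, which then tends to $0$. Suppose next that $z^n\to z$, and use the coupling of Lemma~\ref{lem:Donsker}. The integral converges to $m(\theta)\int_0^LX^z$. By \eqref{eq:muI}, every point of $[0,L]$ is a limit of points of $\supp\mu_I$, so the constraint eventually fails unless $X^z\ge0$ on $[0,L]$. The reverse Fatou lemma and \eqref{eq:scaling} give \eqref{eq:upperblock}.

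Now $\sum_I\log\overline b_I=\frac T{L_n}\int_\T\log\overline b_{I(\theta)}\,d\theta$, and the integrand is nonpositive. Hence
$$
\limsup_n\frac{\log N(nK)-\Phi(nK)}T\le\int_{\{m>0\}}\frac1L\log Z\bigl((\sigma m)^{2/5}L\bigr)\,d\theta .
$$
We let $L\to\infty$ and use the reverse Fatou lemma once more. By \eqref{eq:lambda} and \eqref{eq:I}, the left-hand side is at most $-\lambda\II(K)$.

\subsection{The lower bound}\label{sec:lower}
Fix $\delta>0$ and keep only the term $x=x_n$ in \eqref{eq:exact}. If $Y>0$ everywhere, then $h_x\le h_{Q_n}\le nh_K$. We require that $Y>0$ on every block, that $\bY\in\BB$ at the start of every block, and that the event of Lemma~\ref{lem:closing} occurs. The Markov property gives
$$
N(nK)\ge cR^{-2}T^{-3}\,e^{\Phi(nK)-\delta T\mu_n(\T)}\prod_{I\ne I_*}\underline b_I,
$$
where
$$
\underline b_I:=\inf_{z\in\BB}\E\Bigl[e^{-\int(Y_I^z-\delta)d\mu_I};\ Y_I^z>0\text{ on }[0,L_n],\ (Y_I^z,\dot Y_I^z)(L_n)\in\BB\Bigr].
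$$
The shift by $\delta$ takes care of the blocks where $\mu_I$ is large, because the exponential is at least $1$ whenever $Y_I^z<\delta$. By Lemma~\ref{lem:Donsker}, compactness and \eqref{eq:tube}, we thus have
$$
\liminf_n\min_I\underline b_I\ge c_\delta^L .
$$
The constraints in $\underline b_I$ are open. Hence Lemma~\ref{lem:Donsker}, \eqref{eq:muI} and Fatou's lemma also give
$$
\liminf_n\underline b_{I(\theta)}\ge\underline Z^{\sigma(\theta),m(\theta)}(L)\quad\text{for almost every }\theta .
$$
The uniform bound allows us to apply Fatou's lemma in $\theta$, and we get
$$
\liminf_n\frac{\log N(nK)-\Phi(nK)}T\ge-\delta\mu(\T)+\int_\T\frac1L\log\underline Z^{\sigma(\theta),m(\theta)}(L)\,d\theta .
$$
By Proposition~\ref{prop:kolmo}, the integrand is bounded below by the integrable function $\log c_\delta-\delta m$, and its limit as $L\to\infty$ is at least $-\lambda(\sigma m)^{2/5}$. We let $L\to\infty$ and then $\delta\to0$. This gives the lower bound $-\lambda\II(K)$ and completes the proof of Theorem~\ref{theo:main}. \qed

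\subsection{Proof of Theorem~\ref{theo:explicit}}
Since $g_n$ minimizes $\Psi_n$ and $g_0$ minimizes $J$,
$$
\bigl|\Phi(nK)-3\kappa R^2\AP(K_0)\bigr|=\bigl|\Psi_n(g_n)-\kappa R^2J(g_0)\bigr|\le\sup_{\GG_A}\bigl|\Psi_n-\kappa R^2J\bigr| .
$$
Assertion (1) follows from Lemma~\ref{lem:F} and Theorem~\ref{theo:main}, because $T=o(R^{1/2})$. Assertion (2) is Theorem~\ref{theo:main} combined with Proposition~\ref{prop:regular} and the identity $\int g_0\,dS_K=\AP(K_0)$.

For the unit disk, $g_0\equiv1$ on $\T$ and $\AP(K_0)=\II(K)=2\pi$. We have
$$
\sum_{v\ne0}\frac{|v|^{-s}}{\gcd v}=\frac{\zeta(s+1)}{\zeta(s)}\cdot4\zeta(s/2)L(s/2,\chi_4),\qquad\Re s>2 .
$$
We write $F(g_0/R)$ by Mellin inversion and move the contour to $\Re s=3/2$. The only pole crossed is $s=2$, with residue $2\pi\kappa R^2$. Inserting this in (2) gives (3). \qed

\subsection{Proof of Theorem~\ref{theo:gap}}
Let $D(P):=(RT)^{-1}\int\varphi\,(nh_K-h_P)\,d\mu$, and let $s\in\R$ be so small that $1+s\varphi>0$.

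\smallskip\noindent\emph{Step 1.}
We show that
\begin{equation}\label{eq:tilt}
\log\sum_{P\subset nK}e^{-sTD(P)}\le\Psi_n(g_0)-\lambda T\int_{\partial K_0}(1+s\varphi)^{2/5}k^{2/5}+o(T),
\end{equation}
where integrals over $\partial K_0$ are taken with respect to affine arc length.

We use \eqref{eq:exact} with $g=g_0$, and we repeat Section~\ref{sec:upper} with $nK_0$ in place of $Q_n$ and $(1+s\varphi)\mu$ in place of $\mu_n$. This is legitimate because $h_{K_0}=h_K$ on $\supp\mu$. The convergence \eqref{eq:muI}, with density $(1+s\varphi)m$, is now Lebesgue's differentiation theorem.

The only other change is that $nS_{K_0}=\nu_1[g_0]-E_1[g_0]$. By \eqref{eq:ab} and $n=RT^5/3$, the right-hand side of \eqref{eq:Y} acquires the deterministic term
$$
-\tfrac13\bigl(a_n(t/T)\,dt+d\,[b_n(t/T)]\bigr).
$$
On a block $I$, this adds to $Y_I^z$ a deterministic solution of the homogeneous equation, which is absorbed by the supremum over $z$, and a function bounded by
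$$
e_I:=C_L\int_I(|a_n|+|b_n|)(t/T)\,dt .
$$
We have $\int_\T e_{I(\theta)}\,d\theta\lesssim_L\eps_n$, so $e_{I(\theta)}\to0$ almost everywhere along a subsequence. The proof of \eqref{eq:upperblock} therefore goes through, and \eqref{eq:tilt} follows.

\smallskip\noindent\emph{Step 2.}
We divide by $N(nK)$ and use Theorem~\ref{theo:main} and Proposition~\ref{prop:regular}. With $D_\infty:=\frac{2\lambda}5\int_{\partial K_0}\varphi k^{2/5}$, we find
$$
\limsup_n\frac1T\log\E e^{-sTD(P_n)}\le-\lambda\int_{\partial K_0}\bigl((1+s\varphi)^{2/5}-1\bigr)k^{2/5}=-sD_\infty+O(s^2).
$$
Markov's inequality, with small $s$ of either sign, shows that for every $\eps>0$ there is $c>0$ such that $\mathbb P(|D(P_n)-D_\infty|>\eps)\le e^{-cT}$ for large $n$. This is the first assertion. For the disk we take $\varphi=1$, and we use $\mu=d\theta$ and $(RT)^{15}=27n^7/(16\kappa^4)$. \qed

\begin{thebibliography}{99}

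\bibitem{B95} I.~B\'ar\'any. The limit shape of convex lattice polygons. \emph{Discrete Comput. Geom.}, 13:279--295, 1995.

\bibitem{B97} I.~B\'ar\'any. Affine perimeter and limit shape. \emph{J. Reine Angew. Math.}, 484:71--84, 1997.

\bibitem{B02} I.~B\'ar\'any. Random points, convex bodies, lattices. In \emph{Proceedings of the International Congress of Mathematicians}, Vol.~III, Beijing, 2002.

\bibitem{BP} I.~B\'ar\'any and M.~Prodromou. On maximal convex lattice polygons inscribed in a plane convex set. \emph{Israel J. Math.}, 154:337--360, 2006.

\bibitem{BH} A.~Barvinok and J.~A. Hartigan. Maximum entropy Gaussian approximations for the number of integer points and volumes of polytopes. \emph{Adv. in Appl. Math.}, 45:252--289, 2010.

\bibitem{BDJM} O.~Bodini, P.~Duchon, A.~Jacquot, and L.~Mutafchiev. Asymptotic analysis and random sampling of digitally convex polyominoes. In \emph{Discrete Geometry for Computer Imagery}, Lecture Notes in Comput. Sci. 7749, pages 95--106. Springer, 2013.

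\bibitem{BZ} L.~V. Bogachev and S.~M. Zarbaliev. Universality of the limit shape of convex lattice polygonal lines. \emph{Ann. Probab.}, 39:2271--2317, 2011.

\bibitem{BM} T.~Buffi\`ere and P.~Marchal. Fluctuations of lattice zonotopes and polygons. arXiv:2303.18045.

\bibitem{BE} J.~Bureaux and N.~Enriquez. On the number of lattice convex chains. \emph{Discrete Anal.}, Paper No.~19, 2016.

\bibitem{CGMM} K.~Carrapatoso, P.~Gabriel, R.~Medina, and S.~Mischler. Constructive Krein-Rutman result for kinetic Fokker-Planck equations in a domain. arXiv:2407.10530.

\bibitem{EK} S.~N. Ethier and T.~G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{Fr} J.~Franel. Les suites de Farey et le probl\`eme des nombres premiers. \emph{Nachr. Ges. Wiss. G\"ottingen}, pages 198--201, 1924.

\bibitem{GMOR} G.~Gy\"orgyi, N.~R. Moloney, K.~Ozog\'any, and Z.~R\'acz. Maximal height statistics for $1/f^\alpha$ signals. \emph{Phys. Rev. E}, 75:021123, 2007.

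\bibitem{HCS} H.~J. Hilhorst, P.~Calka, and G.~Schehr. Sylvester's question and the random acceleration process. \emph{J. Stat. Mech.}, P10010, 2008.

\bibitem{LRR} T.~Leli\`evre, M.~Ramil, and J.~Reygner. Quasi-stationary distribution for the Langevin process in cylindrical domains, Part~I. \emph{Stochastic Process. Appl.}, 144:173--201, 2022.

\bibitem{MV} H.~L. Montgomery and R.~C. Vaughan. \emph{Multiplicative Number Theory I}. Cambridge University Press, 2007.

\bibitem{OA} OpenAI. The quasi-Riemann hypothesis (alternate 11/12 proof). Preprint, 2026.

\bibitem{Sch} R.~Schneider. \emph{Convex Bodies: The Brunn-Minkowski Theory}. Cambridge University Press, second edition, 2014.

\bibitem{Si} Ya.~G. Sinai. Probabilistic approach to the analysis of statistics for convex polygonal lines. \emph{Funct. Anal. Appl.}, 28:108--113, 1994.

\bibitem{Ti} E.~C. Titchmarsh. \emph{The Theory of the Riemann Zeta-Function}. Oxford University Press, second edition, 1986.

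\bibitem{V} A.~M. Vershik. The limit shape of convex lattice polygons and related topics. \emph{Funct. Anal. Appl.}, 28:13--20, 1994.

\bibitem{VZ} A.~Vershik and O.~Zeitouni. Large deviations in the geometry of convex lattice polygons. \emph{Israel J. Math.}, 109:13--27, 1999.

\end{thebibliography}

\end{document}
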